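\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fW}{\mathfrak{W}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\Ud}{\dot{\mathrm{U}}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\osp}{\mathfrak{osp}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
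\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sm}{sm}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\con}{con}
\DeclareMathOperator{\capp}{cap}

\begin{document}

\title{A categorification of the quantum supergroups of defect one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a differential graded 2-category of Khovanov--Lauda--Rouquier type for each of the Lie superalgebras $\gl(m|1)$, $\osp(2|2n)$, $\osp(m|2)$, $F(4)$, $G(3)$ and $D(2,1;\alpha)$ with $\alpha$ rational. The construction applies more generally to Borcherds superalgebras whose simple roots are even and real, or odd and isotropic. The generating 1-morphisms are biadjoint, and the 2-morphism spaces have bases indexed by decorated matchings. Over $\Q(q)$, the Grothendieck ring of twisted complexes is the entire modified quantum supergroup.
\end{abstract}

\maketitle

\section{Introduction}

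All vector spaces and categories are over $\C$, and the Koszul sign rule is always in force. A \emph{dg space} is a $\Z$-graded superspace with an odd differential $d$ of degree zero. Thus complexes are 2-periodic, and the homological shift is the parity shift $\Pi$. The purpose of this paper is to construct a dg 2-category $\fU$ which categorifies an entire quantum supergroup having an isotropic odd simple root.

For Kac--Moody algebras, the corresponding 2-categories are due to Lauda, Khovanov--Lauda and Rouquier \cite{La,KL3,Ro}, and their non-degeneracy was proved in general by Webster \cite{We}. Their super analogs \cite{KKT,HW,EL,BE} require all odd simple roots to be non-isotropic, which in finite type leaves only $\osp(1|2n)$. An isotropic root brings in the relation $e^2=0$. Khovanov \cite{Kh} categorified this relation by a crossing whose differential is the identity. In this way he treated the positive half of quantum $\gl(1|2)$, and Khovanov and Sussan \cite{KS} went on to the positive half of quantum $\gl(m|1)$. In rank one there are also Tian's categorification of quantum $\mathfrak{sl}(1|1)$ \cite{Ti} and several categorifications of its representations \cite{Sar,EPV,MR}. The problem addressed here is to put the two halves together, in higher rank, into a 2-category with biadjoint generators. We know of no earlier categorification of an entire orthosymplectic or exceptional quantum supergroup with an isotropic root.

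Let $\Ud$ be the modified quantum supergroup of Definition \ref{def:U}. This covers the basic classical Lie superalgebras of defect one, with $\alpha$ rational in the case of $D(2,1;\alpha)$. Our main result, Theorem \ref{thm:main}, is an isomorphism
\[
\Ud\ \xrightarrow{\ \sim\ }\ \Q(q)\otimes_{\Z[q,q^{-1}]}K_0(\Tw\fU),
\]
where $\Tw\fU$ is the homotopy 2-category of twisted complexes. Every defining relation of $\Ud$ is lifted to an isomorphism there. We do not complete $\Tw\fU$ under idempotents, and we do not decide whether its Grothendieck group has torsion. Superalgebras of higher defect, such as $\gl(2|2)$, are outside the scope of the method, because they would need dots of both positive and negative degree.

There are two ideas. The first is to model an isotropic root on the Frobenius Heisenberg category \cite{Sav,BSW1} of a four-dimensional superalgebra, generated by a Clifford variable $c$ and an exterior variable $\theta$. Our differential sends $\theta$ to the dot. This makes the square of the generator contractible, as in \cite{Kh}. The Clifford variable is removed at the end by a Morita reduction like the one in \cite{KKT}.

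The second idea is to define the 2-morphism spaces directly, as spaces of rational functions indexed by matchings and subject to residue conditions. This extends the construction of Hecke algebras by Ginzburg, Kapranov and Vasserot \cite{GKV} to diagrams with cups and caps. Inverting linear combinations of dots is also the technique behind the basis theorems in \cite{BSW2,BWW}. In our setting the basis theorem is easy, and the work lies in showing that composition is well defined and associative. We reduce this to the known basis theorems in rank one.

The remaining sections have the following contents.
\begin{itemize}
\item Section \ref{sec2} defines the spaces of rational functions and the operations of insertion and contraction.
\item Section \ref{sec3} identifies these with 2-morphism spaces of known 2-categories when there is only one color.
\item Section \ref{sec4} passes to many colors. It produces a dg 2-category $\fW$ and proves its basis theorem, Theorem \ref{thm:basis}.
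\item Section \ref{sec5} establishes the relations between the 1-morphisms of $\fW$.
\item Section \ref{sec6} constructs $\fU$ from $\fW$ and computes its Grothendieck ring.
\end{itemize}

\section{Definition and first properties of the residue spaces}\label{sec2}

Fix a finite set $I$ of \emph{colors} with a parity function $p:I\to\Z/2$. Fix also a lattice $X$ with a $\Q$-valued symmetric bilinear form, and linearly independent elements $\alpha_i\in X$ $(i\in I)$. We make three assumptions.
\begin{itemize}
\item For even $i$, the number $d_i:=(\alpha_i,\alpha_i)/2$ is a positive integer. For odd $i$, we have $(\alpha_i,\alpha_i)=0$, and we put $d_i:=1$.
\item The number $\lambda_i:=(\lambda,\alpha_i)/d_i$ is an integer for all $\lambda\in X$.
\item The number $a_{ij}:=(\alpha_i,\alpha_j)/d_i$ is non-positive for $i\neq j$.
\end{itemize}
Quantum integers $[n]_i$ and divided powers of color $i$ are taken at $q^{d_i}$.

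\begin{definition}\label{def:U}
Let $\Ud$ be the $\Q(q)$-algebra with orthogonal idempotents $1_\lambda$ $(\lambda\in X)$ and generators $e_i1_\lambda=1_{\lambda+\alpha_i}e_i$ and $f_i1_\lambda=1_{\lambda-\alpha_i}f_i$, subject to
\begin{align}
\big(e_if_j-(-1)^{p(i)p(j)}f_je_i\big)1_\lambda&=
\begin{cases}\delta_{ij}[\lambda_i]_i1_\lambda&\text{if $i$ is even,}\\
\delta_{ij}(q^{\lambda_i}-q^{-\lambda_i})1_\lambda&\text{if $i$ is odd,}\end{cases}\label{U1}\\
\sum_{r+s=1-a_{ij}}(-1)^re_i^{(r)}e_je_i^{(s)}1_\lambda&=0\qquad\text{if $i$ is even and $j\ne i$,}\label{U2}\\
(e_ie_j+e_je_i)1_\lambda&=0\qquad\text{if $i,j$ are odd and $a_{ij}=0$,}\label{U3}
\end{align}
together with \eqref{U2} and \eqref{U3} for the $f_i$. In \eqref{U3} we allow $i=j$.
\end{definition}

\begin{remark}
The customary normalization is obtained by dividing each odd $f_i$ by $q-q^{-1}$. After rescaling the invariant form, our assumptions hold for the distinguished simple systems of $\gl(m|1)$, $\osp(2|2n)$, $\osp(m|2)$ with $m\ge3$, $F(4)$ and $G(3)$. They hold for $D(2,1;\alpha)$ when $\alpha\in\Q_{>0}$. Every rational $\alpha\ne0,-1$ is moved into this range by the symmetries $\alpha\mapsto\alpha^{-1}$ and $\alpha\mapsto-1-\alpha$.
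\end{remark}

A strand of color $i$ will carry a \emph{dot} $x$ of degree $2d_i$ and \emph{tokens} from a superalgebra $A_i$. For even $i$, let $A_i:=\C$, $\tr:=\mathrm{id}$ and $\tau:=1$. For odd $i$, let
\[
A_i:=\C\langle c,\theta\rangle/(c^2-1,\ \theta^2,\ c\theta+\theta c),
\]
where $c$ and $\theta$ are odd of degrees $0$ and $2$. The formulas $\tr(c\theta)=1$ and $\tr(1)=\tr(c)=\tr(\theta)=0$ define an even, supersymmetric, non-degenerate trace. Its Casimir element is
\[
\tau:=(c_1-c_2)(\theta_1-\theta_2)\in A_i\otimes A_i,
\]
where subscripts indicate tensor factors. In both cases $\tau$ is symmetric, and
\begin{equation}\label{tau}
\tau(a\otimes1)=(1\otimes a)\tau,\qquad \tau(1\otimes a)=(a\otimes 1)\tau,\qquad(1\otimes\tr)(\tau)=1.
\end{equation}
Give $A_i[x]$ the differential with $d\theta=x$ and $dc=dx=0$; it is zero for even $i$. For odd $i$, we have
\begin{equation}\label{dtau}
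\tau^2=0,\qquad d\tau=-(c_1-c_2)(x_1-x_2),\qquad \tr\circ\, d=0.
\end{equation}

Define rational functions
\[
Z_{ij}(u,v):=\begin{cases}1&\text{if }a_{ij}=0,\\ u^{-a_{ij}}+v^{-a_{ji}}&\text{if }a_{ij}<0,\\ -(u-v)^{-2}&\text{if $i=j$ is even.}\end{cases}
\]
Choose signs $s_i(\lambda)$ such that $s_i(\lambda+\alpha_j)=-s_i(\lambda)$ if $i=j$ is even, and $s_i(\lambda+\alpha_j)=s_i(\lambda)$ otherwise. Let $\Gamma_\lambda$ be the polynomial algebra on even generators $h_{i,r}$ $(i\in I,\ r\ge1)$ of degree $2d_ir$, with zero differential. The \emph{bubble series} are
\[
O^+_{i,\lambda}(u):=s_i(\lambda)u^{\lambda_i}\Big(1+\sum_{r\ge1}h_{i,r}u^{-r}\Big),\qquad O^-_{i,\lambda}(u):=-O^+_{i,\lambda}(u)^{-1}.
\]
We write $\Res_u$ for the coefficient of $u^{-1}$ in the expansion at $u=\infty$.

Let $\bw$ be a word in letters $E_i,F_i$ $(i\in I)$. Draw its letters from left to right as points, called \emph{legs}, on the upper boundary of a disc. A \emph{simple diagram} is a family of embedded oriented arcs in general position which uses each leg once, each arc running from a leg $F_i$ to a leg $E_i$. Distinct arcs may cross. The resulting pairing of the legs is a \emph{matching}. We draw a matching by straight chords, and we speak of its arcs and crossings in this sense. An arc $\beta$ cuts the disc into closed regions $L(\beta)$ and $R(\beta)$, to its left and right.

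Fix $\lambda\in X$. For a matching $m$, put
\[
R_m:=\Gamma_\lambda\otimes\C(x_\beta:\beta\in m)\otimes\bigotimes_{\beta\in m}A_{\mathrm{color}(\beta)},\qquad V_\lambda(\bw):=\bigoplus_m R_m[m].
\]
We write $f=\sum f_m[m]$ for an element of $V_\lambda(\bw)$. For a leg $k$, the operator $x_k$ multiplies $f_m$ by the variable of the arc ending at $k$. We omit the colors from $Z$ when its arguments determine them.

The intervals into which the legs divide the boundary are \emph{gaps}. The outer gap has weight $\lambda$, and the weight increases by $\alpha_j$ on passing from the right to the left of an arc of color $j$. To a gap of weight $\mu$ we attach the homomorphism $\Gamma_\mu\to\Gamma_\lambda[x_1,x_2,\dots]$ defined by
\begin{equation}\label{slide}
O^+_{i,\mu}(u)\mapsto O^+_{i,\lambda}(u)\prod_n Z(u,x_n)^{\mp1}.
\end{equation}
The product is over the legs $n$ to the right of the gap, with exponent $-1$ for a letter $E_j$ and $+1$ for a letter $F_j$. The leading terms on the two sides agree by the choice of signs. The images of $O^\pm_{i,\mu}$ are the \emph{series in that gap}.

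A bigon between two arcs is \emph{parallel} if both of its sides start at the same corner, and \emph{antiparallel} otherwise. For arcs $\beta,\gamma$ of a simple diagram $D$, remove bigons until they meet at most once, and let $e(\beta,\gamma)$ count the parallel ones removed. If $m$ is the matching of $D$, set
\[
[D]:=\prod_{\{\beta,\gamma\}}Z(x_\beta,x_\gamma)^{e(\beta,\gamma)}\,[m].
\]
To see that this is well defined, consider the Euler characteristic
\[
\omega(\beta,\gamma):=\chi\big(L(\beta)\cap R(\gamma)\big).
\]
It drops by one when a parallel bigon is removed, and it is unchanged when an antiparallel one is removed. So $e(\beta,\gamma)$ is $\omega(\beta,\gamma)$ minus its value for the straight chords. The rule is local, so a part of a simple diagram may be simplified first.

Degrees of diagrams are defined as in \cite{KL3}. An upward crossing has degree $-(\alpha_i,\alpha_j)$. A cup or cap with weight $\mu$ on its outside has degree $\frac12(\alpha_i,\alpha_i)\pm(\mu,\alpha_i)$, with the sign $+$ if it turns counterclockwise. All the constructions below are homogeneous.

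Two disjoint arcs $\beta,\gamma$ of $m$ of the same color are \emph{parallel} if, in one of the two orders, $L(\beta)\subset L(\gamma)$. We always take them in this order. Otherwise they are \emph{antiparallel}. Exchanging the heads of two antiparallel arcs gives antiparallel arcs again. Exchanging the heads of two parallel arcs gives a matching $m^\times$ in which the new arcs cross. The oriented smoothing of this crossing is a simple diagram with matching $m$. In particular, $m^\times$ has more crossings than $m$.

Suppose that $g\in R_{m^\times}$ has no pole where the variables of the two new arcs agree. Define $\sm(g[m^\times])$ by smoothing the crossing, putting $\tau$ on the two segments which replace it, and setting the two variables equal. By \eqref{tau}, it does not matter where the tokens of $g$ were placed along the arcs.

\begin{definition}\label{def:P}
The \emph{residue space} $P_\lambda(\bw)$ consists of the $f\in V_\lambda(\bw)$ satisfying the following for every matching $m$.
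\begin{itemize}
\item[(P1)] The product $f_m\prod(x_\beta-x_\gamma)$, taken over the parallel pairs of $m$, is a polynomial in the dots.
\item[(P2)] For each parallel pair, $\big((x_\beta-x_\gamma)f_m[m]\big)\big|_{x_\beta=x_\gamma}=\sm\big(f_{m^\times}[m^\times]\big)$.
\end{itemize}
\end{definition}

For example, the unique matching on $E_iF_i$ or $F_iE_i$ gives a \emph{cup}. If $m$ consists of two crossing arcs, the \emph{crossing} $\psi$ is $[m]$ when their colors differ. When their colors agree, it is
\begin{equation}\label{psi}
\psi:=[m]+\frac{\tau}{x_\beta-x_\gamma}[m'],
\end{equation}
where $m'=\{\beta,\gamma\}$ is the smoothing of $m$.

We need two operations. The \emph{insertion} of $g\in P_\mu(\bv)$ into a gap of weight $\mu$ of $f\in P_\lambda(\bw)$ is obtained by drawing the matchings of $g$ inside the gap and multiplying coefficients, using \eqref{slide}.

For the second, let $k,k+1$ be adjacent legs of color $i$ with opposite orientations. Call this pair \emph{positive} if it reads $F_iE_i$, and \emph{negative} otherwise. Accordingly, let $O_k$ be the series $O_i^+$ or $O_i^-$ in the gap just to the right of the pair. The \emph{contraction} $\con_k:=J_k+T_k$ is defined on a component $f_m[m]$ of $f\in P_\lambda(\bw)$ as follows.
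\begin{itemize}
\item If the arcs at $k$ and $k+1$ cross, the component contributes zero.
\item If they are distinct and disjoint, they are antiparallel. Then $J_k$ joins them by a cap, sets their variables equal, multiplies their tokens, and evaluates the resulting simple diagram. This is permitted by (P1).
\item If they are the same arc, with variable $u$, then $T_k$ deletes this arc and replaces $f_m$ by $\Res_u O_k(u)\tr(f_m)$. The trace is applied to the tokens of the deleted arc.
\end{itemize}
For now, $\con_kf$ is only known to lie in the space $V_\lambda$ of the shorter word.

\begin{lemma}\label{lem:first}
\begin{enumerate}
\item The residue spaces are preserved by dots and tokens on the legs, by $d$, by insertion and by $T_k$.
\item Insertions are associative, and insertions at different places commute. Contracting two legs of one factor commutes with insertion. Cups and contractions satisfy the zigzag identities. The differential commutes with contractions and is a derivation for insertion.
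\item If $f\in P_\lambda(\bw)$ and $m$ has the most crossings among the matchings with $f_m\ne0$, then $f_m$ is a polynomial.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A function of the leg variables has the same restriction to the diagonal on $m$ and on $m^\times$, so multiplying by it preserves (P2). The same is true for tokens by \eqref{tau}. It is true for $d$ because $d\tau$ vanishes on the diagonal. For an insertion, the conditions for two arcs from the same factor are inherited. For arcs from different factors there is no pole, and the component at $m^\times$ is zero. For $T_k$, the denominators involving $u$ have the form $u-x_\beta$. Hence expansion at $u=\infty$ creates no new poles and commutes with restriction to the other diagonals.

(2) These assertions hold term by term. One uses that $[D]$ is local, that two legs of opposite orientation with equal color and variable cancel in \eqref{slide}, and that $\tr\circ\,d=0$.

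(3) This follows from (P1) and (P2), since each $f_{m^\times}$ is zero.
\end{proof}

The next lemma describes how $\omega$ behaves under these operations. For a pair $k,k+1$ as above and an arc $\rho$ ending elsewhere, put $\kappa_k(\rho):=0$ if the pair is negative and lies in $L(\rho)$, and $\kappa_k(\rho):=1$ otherwise.

\begin{lemma}\label{lem:euler}
\begin{enumerate}
\item If $\beta$ and $\gamma$ cross once, smoothing the crossing preserves $\omega(\beta,\rho)+\omega(\gamma,\rho)$.
\item If disjoint arcs $\beta,\gamma$ at $k,k+1$ are joined into $\eta$, then $\omega(\eta,\rho)=\omega(\beta,\rho)+\omega(\gamma,\rho)-\kappa_k(\rho)$.
\item Let $\beta$ be the short arc joining $k$ and $k+1$. Then $\omega(\beta,\rho)-\kappa_k(\rho)$ is $0$ if the pair lies in $R(\rho)$. If the pair lies in $L(\rho)$, it is $-1$ for a positive pair and $+1$ for a negative pair.
\end{enumerate}
\end{lemma}

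\begin{proof}
(1) The left sides of the new arcs are $L(\beta)\cap L(\gamma)$ and $L(\beta)\cup L(\gamma)$, so this is inclusion--exclusion.

(2) For a positive pair, $L(\beta)\cup L(\gamma)$ is the whole disc, and $L(\eta)$ is $L(\beta)\cap L(\gamma)$ with the gap capped off. Use inclusion--exclusion and $\chi(R(\rho))=1$. For a negative pair, $L(\beta)$ and $L(\gamma)$ are disjoint, and $L(\eta)$ is their union with a connecting strip along the cap. The strip lowers the Euler characteristic by one exactly when it lies in $R(\rho)$.

(3) The region $L(\beta)$ is a small half disc for a positive pair, and the complement of one for a negative pair.
\end{proof}

\section{Comparison with the 2-categories of rank one}\label{sec3}

In this section all legs have a fixed color $i$. Let $P^0(\bw)$ be defined as in Definition \ref{def:P}, but with $\Gamma_\lambda$ replaced by $\C$ and with $O^\pm=\pm1$ in the outer gap.

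For even $i$, let $\fN$ be the even weight part of Lauda's 2-category for $\mathfrak{sl}_2$ \cite{La}, in the conventions of \cite[\S3]{BWW}. We multiply the cap $FE1_\lambda\Rightarrow1_\lambda$ and the cup $1_{\lambda+2}\Rightarrow EF1_{\lambda+2}$ by $(-1)^{\lambda/2}$. For odd $i$, let $\fN$ be the Frobenius Heisenberg category of $A_i$ of central charge zero \cite{Sav,BSW1}. Let $N(\bw)$ be the quotient of $\Hom_\fN(1,\bw)$ by the action of the elements of positive degree in $\End_\fN(1)$. In the even case, $1$ is the identity 1-morphism of the weight $0$. We use the following facts.

\begin{itemize}
\item[(N1)] $\fN$ is strictly pivotal. Tokens commute with dots and slide through crossings. The upward crossing satisfies $x_1\psi-\psi x_2=\psi x_1-x_2\psi=\tau$. Its square is $0$ for even $i$ and $1$ for odd $i$.
\item[(N2)] The two sideways crossings are mutually inverse modulo diagrams which factor through an identity 1-morphism. The braid relations, in all orientations, hold modulo diagrams with fewer crossings.
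\item[(N3)] Choose for each matching a diagram with the least possible number of crossings. Decorating each arc by an element of a basis of $A_i[x]$ gives a basis of $N(\bw)$. A diagram with $r$ crossings is a combination of basis elements with at most $r$ crossings. The same holds for $\Hom_\fN(1,\bw)$ as an $\End_\fN(1)$-module, in every weight.
\item[(N4)] In $N(\bw)$, a loop decorated by $ax^r$ and lying in a gap equals $\Res_uO^\pm(u)u^r\tr(a)$. A curl pointing into a gap, on a strand with dot $x$, equals $\pm\Res_uO^\pm(u)/(u-x)$. Here $O^\pm$ are the series in that gap, and the sign is $+$ for counterclockwise loops and curls.
\end{itemize}

For even $i$, (N3) is \cite[Theorem 1.3]{KL3}. The other facts are the defining relations and their consequences for curls and bubbles, which are collected in generating function form in \cite[\S3]{BWW}. For odd $i$, (N1)--(N3) are the relations and the basis theorem of \cite{BSW1}. In central charge zero, both curls and all double crossings are identities. Since $Z_{ii}=1$, (N4) then only asks that all decorated loops vanish in $N(\bw)$.

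To see this, move a loop across a strand. Each error term from sliding a dot merges the loop with the strand, and so has both factors of $\tau$ on a single component. It vanishes because $\theta$ is supercentral and $\tau$ is divisible by $\theta_1-\theta_2$. So every loop can be moved to the outer region, where it is zero in $N(\bw)$.

\begin{theorem}\label{thm:rankone}
There are isomorphisms $N(\bw)\cong P^0(\bw)$ under which attaching a cap at the legs $k,k+1$ corresponds to $\con_k$.
\end{theorem}

\begin{proof}
Let $S$ be the polynomial algebra in the leg variables. For a matching $m$, let $\Lambda_m\subset\operatorname{Spec}S$ be the linear subspace on which matched variables agree. Order the matchings by their number of crossings. By (N1) and (N3), the $S$-module $N(\bw)$ has a filtration whose layers are $\bigotimes_{\beta\in m}A_i[x_\beta]$, one for each $m$. These are free over the coordinate rings of distinct subspaces of the same dimension. Hence $N(\bw)$ embeds in the direct sum of its localizations at the generic points of the $\Lambda_m$, and the summand indexed by $m$ is the localization of that layer.

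Put $\Phi:=(x_1-x_2)\psi-\tau$. Dots and tokens slide through $\Phi$ exactly. Given a simple diagram $D$, place $\Phi$ at each crossing and divide by the corresponding differences $x_1-x_2$. The result lies in the summand indexed by the matching of $D$. It obeys the rules defining $[D]$. Indeed, the value $Z_{ii}$ of a parallel bigon follows from (N1) and, for odd $i$, from $\tau^2=0$. For an antiparallel bigon or a braid move, the two sides lie in one summand, and they agree there by (N2). We have thus embedded $N(\bw)$ in $\bigoplus_mR_m[m]$. The undecorated basis diagram for $m$ becomes $[m]$ plus terms with fewer crossings, and the crossing becomes \eqref{psi}.

Next we check (P1) and (P2). Localize at the generic point of a prime divisor of some $\Lambda_m$. The localization of $N(\bw)$ is generated, over dots and tokens, by any elements which generate the surviving layers. There are three cases.
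\begin{itemize}
\item The divisor is not a diagonal $x_\beta=x_\gamma$. One layer survives, and $[m]$ generates it.
\item The divisor is the diagonal of two antiparallel arcs. Two layers survive, and they are generated by the two elements $[m]$, whose definition does not involve dividing by $x_\beta-x_\gamma$.
\item The divisor lies on $\Lambda_m$ and $\Lambda_{m^\times}$ for a parallel pair $\beta,\gamma$. We may take as generators $[m]$ and the element obtained from $[m^\times]$ by using $\psi$ at the relevant crossing. By \eqref{psi}, the latter is $[m^\times]$ plus $(x_\beta-x_\gamma)^{-1}$ times the smoothing decorated by $\tau$.
\end{itemize}
In each case the generators satisfy the required conditions along the divisor, so $N(\bw)\subseteq P^0(\bw)$. Equality follows from Lemma \ref{lem:first}(3) by subtracting basis elements, starting with those having the most crossings.

Finally, compare the cap with $\con_k$. Both commute with dots and tokens on the remaining legs. To compare their components at a matching $m'$, localize in the remaining variables at the generic point of $\Lambda_{m'}$. The surviving layers belong to $m'\cup\{(k,k+1)\}$ and to the matchings obtained by cutting one arc of $m'$ and leading the two ends to $k$ and $k+1$.

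The first of these layers is spanned by decorated cups inserted into $[m']$, and the two maps agree on them by (N4). If the pieces of the cut arc are disjoint, the layer is generated by $[m]$, and the maps agree by the rules for simple diagrams. If the pieces cross, draw their crossing next to the legs $k,k+1$ and use $\psi$ there. The cap turns this generator into a curl. By \eqref{psi} and \eqref{tau}, $\con_k$ turns it into $\pm\Res_uO^\pm(u)/(u-x)$. These agree by (N4).
\end{proof}

\begin{corollary}\label{cor:rankone}
The operators $J_k$ and $T_k$ preserve the spaces $P^0$, and contractions at disjoint pairs of legs commute on these spaces.
\end{corollary}

\begin{proof}
Caps commute in $\fN$. The operator $T_k$ preserves $P^0$ as in Lemma \ref{lem:first}, and $J_k=\con_k-T_k$.
\end{proof}

\section{The 2-category $\fW$ and its basis theorem}\label{sec4}

We return to arbitrary words. Fix a color $i$ and a matching of the legs of all other colors, whose arcs will be denoted by $\rho$. Consider only the components whose matchings extend this one. Let $K$ be the tensor product of $\Gamma_\lambda$, the field $\C(x_\rho)$ and the token algebras of the arcs $\rho$. Define $\Omega$ by multiplying each component by
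\[
\prod_{\beta,\rho}Z(x_\beta,x_\rho)^{\omega(\beta,\rho)}\qquad(\text{$\beta$ running over the arcs of color $i$})
\]
and then erasing the arcs $\rho$. For a pair $k,k+1$ of color $i$, put
\[
H_k(u):=\prod_\rho Z(u,x_\rho)^{\kappa_k(\rho)}.
\]
These products are polynomials, since the two colors in each factor are different.

\begin{lemma}\label{lem:gauge}
At the generic point of a diagonal of color $i$, an element $f$ satisfies {\rm(P1)} and {\rm(P2)} if and only if $\Omega f$ does. Moreover, $\Omega$ maps $P_\lambda$ into $P^0\otimes K$, and
\[
\Omega J_k=J_k\,H_k(x_k)^{-1}\,\Omega.
\]
\end{lemma}

\begin{proof}
By the description of $e(\beta,\rho)$ in terms of $\omega$, the formula defining $\Omega$ is also valid on $[D]$ when the arcs of color $i$ in $D$ are not straight. Lemma \ref{lem:euler}(1) therefore shows that $\Omega$ commutes with $\sm$ in color $i$. Its multipliers are polynomials which are invertible at the generic point of each diagonal. This gives the first two assertions. The third is Lemma \ref{lem:euler}(2).
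\end{proof}

\begin{lemma}\label{lem:closed}
The operator $J_k$, and hence $\con_k$, preserves the residue spaces.
\end{lemma}

\begin{proof}
Let $f\in P_\lambda(\bw)$, and let the pair have color $i$. The exponents $e(\beta,\gamma)$ are non-negative. So the denominators of $J_kf$ are products of differences of variables of equal color, and it suffices to check (P1) and (P2) at the generic point of each such diagonal. For a diagonal of color $j\ne i$ they hold term by term, because smoothing in color $j$ commutes with joining in color $i$.

For color $i$, let $n$ run over the legs of that color other than $k,k+1$. Put $\pi(u):=\prod_n(u-x_n)$ and $h:=\prod_nH_k(x_n)$. The operator $J_k$ kills multiples of $\pi(x_k)$. As $h$ is the resultant of $\pi$ and $H_k$, there is a polynomial $G$ with $GH_k(x_k)\equiv h$ modulo $\pi(x_k)$. By Lemma \ref{lem:gauge} and Corollary \ref{cor:rankone},
\[
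h\,\Omega J_kf=J_k(G\,\Omega f)\in P^0\otimes K.
\]
Now $h$ is a function of the leg variables which is invertible at the generic point of each diagonal. Another application of Lemma \ref{lem:gauge} finishes the proof.
\end{proof}

\begin{theorem}\label{thm:commute}
Contractions at disjoint pairs $k,k+1$ and $l,l+1$ commute on $P_\lambda(\bw)$.
\end{theorem}

\begin{proof}
If the pairs have different colors, each of $J_k,T_k$ commutes with each of $J_l,T_l$ term by term, since no denominator involves two colors. So suppose that both have color $i$. Fix a matching $m$ of the remaining legs. We compute the $m$-component of $(\con_l\con_k-\con_k\con_l)f$ in three steps.

\emph{Step 1: the terms with one loop cancel.} We have $T_kJ_l=J_lT_k+M_k$. Here $M_k$ is the contribution of the matching, if there is one, which adds to $m$ two disjoint arcs connecting the two pairs. Likewise $T_lJ_k=J_kT_l+M_l$. Both $M_k$ and $M_l$ evaluate the same simple closed curve, after shrinking it towards the first pair or the second. An arc $\gamma$ separating the pairs cuts this curve into one parallel and one antiparallel bigon. The parallel bigon is the one removed when a counterclockwise curve is shrunk into $L(\gamma)$, or a clockwise curve into $R(\gamma)$. By \eqref{slide}, its factor $Z(u,x_\gamma)$ exactly compensates for the change in the bubble series. As the trace is supersymmetric, $M_k=M_l$.

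\emph{Step 2: the terms with two loops.} These come from the matching $m_0$ which adds the two short arcs to $m$. Let $u$ and $v$ be the variables of these arcs at $k$ and $l$. The two orders of taking residues differ only in the expansion of $(u-v)^{-1}$. Hence the $m$-component of $(T_lT_k-T_kT_l)f$ is $\Res_u\Psi(f)$, where
\[
\Psi(f):=O_k(u)O_l(u)\,(\tr\otimes\tr)\big((u-v)f_{m_0}\big)\big|_{v=u}.
\]
This is zero unless the short arcs are parallel, that is, unless one pair is positive and the other negative. In that case $O^+O^-=-1$ shows that $\Psi(f)$ is a rational function of $u$. Write $\Psi^0$ for the same expression in the setting of Section \ref{sec3}. Lemma \ref{lem:euler}(3) and \eqref{slide} give
\begin{equation}\label{gaugePsi}
\Omega\Psi(f)=H_k(u)^{-1}H_l(u)^{-1}\Psi^0(\Omega f).
\end{equation}

We claim that the only finite poles of $\Psi(f)$ are at $u=x_\eta$ for arcs $\eta\in m$ of color $i$. By (P2), $\Psi^0(\Omega f)$ is obtained from $(\Omega f)_{m_0^\times}$ by restricting to the diagonal, inserting $\tau$, taking traces and multiplying by powers of such differences $u-x_\eta$. So it suffices to show that the two crossing chords $\beta,\gamma$ of $m_0^\times$ satisfy
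\[
\omega(\beta,\rho)+\omega(\gamma,\rho)\ge\kappa_k(\rho)+\kappa_l(\rho).
\]
For straight chords, $\omega(\beta,\rho)$ is $1$ if $L(\beta)$ meets $R(\rho)$, and $0$ otherwise. The union $L(\beta)\cup L(\gamma)$ contains the entire boundary except the gap inside the negative pair. It therefore contains the ends of $\rho$, so the left side is at least $1$. The right side equals $2$ only if the negative pair lies in $R(\rho)$. Then both chords have an end in $R(\rho)$, and the left side equals $2$ as well. This proves the claim.

\emph{Step 3: reduction to one color.} By Steps 1 and 2 and the residue theorem, the component we are computing is
\[
D(f):=(J_lJ_kf-J_kJ_lf)_m+\sum_{\eta}\operatorname{res}_{u=x_\eta}\Psi(f),
\]
where $\eta$ runs over the arcs of $m$ of color $i$. Let $D^0$ be the same expression in the setting of Section \ref{sec3}. Steps 1 and 2 apply there too, so $D^0$ vanishes on $P^0\otimes K$ by Corollary \ref{cor:rankone}. By Lemma \ref{lem:gauge} and \eqref{gaugePsi},
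\[
\Omega D(f)=D^0(f'),\qquad\text{where }f':=H_k(x_k)^{-1}H_l(x_l)^{-1}\Omega f.
\]

Let $n$ now run over the legs of color $i$ outside both pairs, and put $\pi(u):=\prod_n(u-x_n)$. For large $r$, the map $D^0$ kills $gf'$ for every polynomial $g$ in the ideal generated by $\pi(x_k)^r$ and $\pi(x_l)^r$. Indeed, $x_k$ and $x_l$ are set equal to variables $x_n$ in every term of the double joins, and the poles of $\Psi^0$ have bounded order. Modulo this ideal, $H_k(x_k)H_l(x_l)$ divides a power $h$ of $\prod_nH_k(x_n)H_l(x_n)$. So for some polynomial $G$ we have
\[
h\,D^0(f')=D^0(hf')=D^0(G\,\Omega f)=0.
\]
Hence $D(f)=0$.
\end{proof}

For a word $\bv$, let $\bv^*$ be the reversed word with the letters $E$ and $F$ exchanged.

\begin{definition}
The dg 2-category $\fW$ has object set $X$. Its 1-morphisms $\lambda\to\mu$ are the words of weight $\mu-\lambda$, where $E_i$ and $F_i$ have weights $\alpha_i$ and $-\alpha_i$. Its 2-morphism spaces are
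\[
\Hom_\fW(\bv1_\lambda,\bw1_\lambda):=P_\mu(\bw\bv^*),
\]
graded by drawing the legs of $\bv$ at the bottom. The vertical composition $f\circ g$ places $f$ to the left of $g$ and contracts the nested pairs of legs between them. The horizontal composition of $f$ and $g$ inserts $g$ into the gap of $f$ between $\bw$ and $\bv^*$. Identity 2-morphisms are nested cups.
\end{definition}

These compositions are defined by Lemmas \ref{lem:first}(1) and \ref{lem:closed}. The two sides of an associativity or interchange law consist of the same insertions and contractions, performed in different orders. They agree, up to the Koszul sign, by Lemma \ref{lem:first}(2) and Theorem \ref{thm:commute}. The cups and caps are closed and satisfy the zigzag identities. Moving a leg around the disc only relabels the matchings and applies \eqref{slide}, and a full turn is the identity. So $\fW$ is strictly pivotal.

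\begin{theorem}\label{thm:basis}
For each matching $m$ there is a composition $\psi_m$ of cups and crossings which equals $[m]$ plus components with fewer crossings. Decorating the head of each arc of $\psi_m$ by an element of a basis of $A_i[x]$, where $i$ is its color, gives a basis of $P_\lambda(\bw)$ as a free $\Gamma_\lambda$-module.
\end{theorem}

\begin{proof}
We construct $\psi_m$ by induction. Take a shortest arc of $m$, with left end $k$. If its other end is $k+1$, delete it and insert a cup afterwards. Otherwise it crosses the arc at $k+1$. Exchanging the legs $k$ and $k+1$ then gives a matching $m'$ with one crossing fewer, and we attach a crossing to $\psi_{m'}$. Contractions never increase the number of crossings. So the only term with as many crossings as $m$ comes from the two leading terms, and it is $[m]$.

The decorated elements are linearly independent by triangularity. They span by Lemma \ref{lem:first}(3) and induction on the number of crossings.
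\end{proof}

\section{Relations in the 2-category $\fW$}\label{sec5}

From now on we adjoin to $\fW$ direct sums, parity shifts, grading shifts and the images of closed even idempotents of degree zero. The grading shift is denoted by $q$, with $(qV)_n=V_{n-1}$.

Consider first words in the letters $E_i$ only. All matchings between two such words are permutations, and composition involves only the operators $J_k$. So components multiply as in an algebra with generators $\varphi_k$ which satisfy the braid relations, permute the dots and tokens, and have $\varphi_k^2=Z(x_k,x_{k+1})$. The crossing is $\psi_k=\varphi_k$ for distinct colors, and $\psi_k=\varphi_k+\tau/(x_k-x_{k+1})$ for equal colors.

For an even color, the elements $-(x_k-x_{k+1})\varphi_k$ satisfy the Coxeter relations, and $\psi_k$ is the associated divided difference operator. So the nil-Hecke algebra acts on $E_i^n$ by closed 2-morphisms. This defines $E_i^{(n)}$, with $E_i^n\cong[n]_i!\,E_i^{(n)}$. Rotation defines $F_i^{(n)}$.

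\begin{lemma}\label{lem:serre}
The following statements hold, as do their rotations involving the $F_i$.
\begin{enumerate}
\item Let $i$ be even and $j\ne i$. There is a closed even isomorphism of degree zero
\[
\bigoplus_{r\text{ even}}E_i^{(r)}E_jE_i^{(1-a_{ij}-r)}\cong\bigoplus_{r\text{ odd}}E_i^{(r)}E_jE_i^{(1-a_{ij}-r)}
\]
which commutes with the tokens on $E_j$.
\item Let $i,j$ be odd. The odd 2-morphism $t:=\frac12(c_1-c_2)\psi:E_iE_j\Rightarrow E_jE_i$ supercommutes with $c_1$ and $c_2$. If $i=j$, then $dt=1$. If $i\ne j$ and $a_{ij}=0$, then $t$ is a closed isomorphism of degree zero.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) On words with a single letter $E_j$ and otherwise letters $E_i$, the dots and crossings satisfy the quiver Hecke relations for the polynomial $Z_{ij}$. For instance, on $E_iE_jE_i$ we have
\[
\psi_1\psi_2\psi_1-\psi_2\psi_1\psi_2=\varphi_1\frac1{x_2-x_3}\varphi_1-\varphi_2\frac1{x_1-x_2}\varphi_2=\frac{Z_{ij}(x_1,x_2)-Z_{ij}(x_3,x_2)}{x_1-x_3}.
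\]
These dots and crossings are closed and commute with the tokens. The assertion is therefore the image of the categorical Serre relation of \cite{KL2,Ro} for the Cartan matrix with off-diagonal entries $a_{ij}$ and $a_{ji}$.

(2) The first assertion holds because $\psi$ interchanges $c_1$ and $c_2$. For $i=j$, \eqref{dtau} gives $d\psi=-(c_1-c_2)$, so $dt=\frac12(c_1-c_2)^2=1$. In the last case, $\psi$ is closed and $\psi^2=1$.
\end{proof}

Let $\sigma:E_iF_j1_\lambda\Rightarrow F_jE_i1_\lambda$ and $\sigma':F_jE_i1_\lambda\Rightarrow E_iF_j1_\lambda$ be the sideways crossings.

\begin{lemma}\label{lem:inv}
If $i\ne j$, then $\sigma$ and $\sigma'$ are closed and mutually inverse. If $i=j$ and $n:=\lambda_i\ge0$, then the 2-morphisms
\[
\sigma,\qquad\capp\circ\,ax^r\quad(0\le r<n,\ \text{$a$ in a basis of $A_i$})
\]
are the components of an isomorphism $\Theta$, not necessarily closed, from $E_iF_i1_\lambda$ to the direct sum of $F_iE_i1_\lambda$ and $n\dim A_i$ shifted copies of $1_\lambda$. For $\lambda_i\le0$, the same holds with $n:=-\lambda_i$ and with $E_i$ and $F_i$ exchanged.
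\end{lemma}

\begin{proof}
For $i\ne j$, both composites are antiparallel bigons. For $i=j$, expand $\sigma'\sigma$ by \eqref{psi}. The two crossing terms give the identity. A crossing term and a smoothing give zero, since the second contraction meets arcs which cross. The two smoothings give a counterclockwise loop. Thus $\sigma'\sigma-1$ is a cup with dot $x$ above a cap with dot $y$, decorated by tokens and by the polynomial
\[
\Res_u\frac{O^+_{i,\lambda}(u)}{(u-x)(u-y)}.
\]
Its degree in $y$ is less than $n$, so $\Theta$ has a left inverse. The same calculation for $\sigma\sigma'$ involves $O^-_{i,\lambda}$, whose degree in $u$ is $-n\le0$. Hence $\sigma\sigma'=1$.

Forget the differential and split idempotents. Then $\Theta$ embeds $\ker\sigma$ as a summand of the sum of copies of $1_\lambda$. By Theorem \ref{thm:basis}, the graded rank of $\Hom(1_\lambda,\ker\sigma)$ over $\Gamma_\lambda$ is a power of $q$ times
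\[
\dim_qA_i\cdot\frac{1-q^{2d_in}}{1-q^{2d_i}}.
\]
So this module has rank $n\dim A_i$, and the complementary summand is zero. The case $\lambda_i\le0$ is symmetric.
\end{proof}

For even $i$, the isomorphism $\Theta$ is closed, and the grading shifts of the copies of $1_\lambda$ add up to $[n]_i$.

For odd $i$ and $j$, let $c_E$ and $c_F$ denote the tokens $c$ on the two strands of $E_iF_j$ or of $F_jE_i$. Since $c_F$ is the mate of an odd involution, $c_F^2=-1$. Therefore
\[
\varepsilon:=\tfrac12(1-c_Ec_F)
\]
is a closed idempotent. It commutes with $\sigma$, with the dots and with the tokens $\theta$. Twisted complexes are always assumed to be finite and one-sided.

\begin{lemma}\label{lem:twisted}
Let $i$ be odd and $n:=\lambda_i\ge0$. There is a closed isomorphism from $\varepsilon E_iF_i1_\lambda$ to a twisted complex whose terms are
\[
\varepsilon F_iE_i1_\lambda,\qquad q^{n-2r}1_\lambda,\qquad\Pi q^{n-2r-2}1_\lambda\qquad(0\le r<n).
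\]
For $\lambda_i\le0$, the same holds with $n:=-\lambda_i$ and with $E_i$ and $F_i$ exchanged.
\end{lemma}

\begin{proof}
From $\capp\circ\,c_E=\capp\circ\,c_F$ we get $\capp\circ\,\varepsilon=\capp$ and $\capp\circ\,c_E\varepsilon=0$. So $\Theta$ restricts to an isomorphism from $\varepsilon E_iF_i1_\lambda$ to the direct sum of the listed terms. Its components are $\sigma$, $\gamma_r:=\capp\circ\,x^r$ and $\gamma'_r:=\capp\circ\,\theta x^r$. Put them in the order
\[
\gamma_0,\dots,\gamma_{n-1},\ \sigma,\ \gamma'_0,\dots,\gamma'_{n-1}.
\]
It suffices to show that the differential of each component factors through the earlier ones.

Suppose that $n>0$. We have $d\gamma_r=0$ and $d\gamma'_r=\gamma_{r+1}$. By \eqref{dtau} and \eqref{psi}, $d\sigma$ is a cup above a cap decorated by tokens $c$, so $(d\sigma)\varepsilon$ factors through $\gamma_0$. Finally, $\gamma_n$ factors through the components of the isomorphism. The coefficient of $\gamma'_{n-1}$ in it is an odd element of $\Gamma_\lambda$, hence zero.

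For $n=0$ we use the twisted complex with terms $1_\lambda$, $\varepsilon F_iE_i1_\lambda$ and $\Pi1_\lambda$, and the assertion is to be read as a homotopy equivalence with this complex. To construct it, write $Y:=\varepsilon E_iF_i1_\lambda$ and $Y':=\varepsilon F_iE_i1_\lambda$. On $Y$ we have $d\sigma=\eta\gamma_0$, where $\eta:1_\lambda\Rightarrow Y'$ is, up to sign, the cup decorated by $c$. Put $\gamma:=\gamma_0\sigma^{-1}$. This is a curl, so it equals the cap of $Y'$ up to sign. Thus $\gamma$ and $\eta$ are closed, and $\gamma\eta=0$ because $\tr(c)=0$. Let $W$ be the twisted complex $1_\lambda\xrightarrow{\eta}Y'\xrightarrow{\gamma}\Pi1_\lambda$. For a suitable sign, $(\pm\gamma_0,\sigma)$ is a closed map from $Y$ to the quotient $1_\lambda\xrightarrow{\eta}Y'$ of $W$. It is a split injection of underlying objects, with cokernel $1_\lambda$, and the quotient map is closed. Hence this two-term complex is an extension of $1_\lambda$ by $Y$. Rotating the resulting triangle exhibits $Y$ as homotopy equivalent to a twisted complex with the three stated terms.
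\end{proof}

\begin{remark}\label{rem:classes}
In all cases, including the separate description for $\lambda_i=0$ given in the proof, the lemma yields
\[
[\varepsilon E_iF_i1_\lambda]-[\varepsilon F_iE_i1_\lambda]=(q^{\lambda_i}-q^{-\lambda_i})[1_\lambda],
\]
because $[\Pi Y]=-[Y]$ and the sum over $r$ telescopes. This is the form in which it will be used.
\end{remark}

\section{The categorification theorem}\label{sec6}

For odd $i$, the token $c$ is a closed isomorphism $E_i\cong\Pi E_i$, so it must be removed before we take Grothendieck groups. Let $C:=\C\langle c\rangle/(c^2-1)$. A $C$-bimodule structure on a 1-morphism $M$ of $\fW$ is a pair of closed odd endomorphisms $\ell,r$ of degree zero with $\ell^2=1$, $r^2=-1$ and $\ell r=-r\ell$. They generate a copy of $\End(\C^{1|1})$. Putting $e:=\frac12(1-\ell r)$, we have
\begin{equation}\label{morita}
M/(\ell-r)M\cong eM,\qquad\ker(\ell-r)=(1-e)M\cong\Pi eM,\qquad M\cong C\otimes\Pi eM.
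\end{equation}
In particular, tensor products over $C$ exist and are images of closed idempotents.

Choose $p:X\to\Z/2$ with $p(\lambda+\alpha_i)=p(\lambda)+p(i)$. Put $C_\lambda:=C$ for odd $\lambda$ and $C_\lambda:=\C$ for even $\lambda$. There is a weak dg 2-category whose 1-morphisms $\lambda\to\mu$ are those of $\fW$ equipped with a $(C_\mu,C_\lambda)$-bimodule structure. Its 2-morphisms are the bimodule maps, and its composition is the tensor product over $C_\mu$. The identity 1-morphism of $\lambda$ is $C_\lambda\otimes1_\lambda$.

For even $i$, put $\sE_i^{(n)}1_\lambda:=C_\lambda\otimes E_i^{(n)}1_\lambda$, and similarly for $\sF_i^{(n)}$. For odd $i$, exactly one side of a strand of color $i$ has odd weight. Let $\sE_i1_\lambda$ be $E_i1_\lambda$, with $C$ acting from that side by $c_E$ if it is the left side, and by $\sqrt{-1}\,c_E$ if it is the right side. Let $\sF_i1_\lambda$ be $F_i1_\lambda$, with $C$ acting by $\sqrt{-1}\,c_F$ on the left or by $c_F$ on the right.

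\begin{definition}
Let $\fU$ be the full sub-2-category whose 1-morphisms are the shifts of products of these 1-morphisms. Let $\Tw\fU$ be obtained by replacing each morphism category of $\fU$ by the homotopy category of its twisted complexes.
\end{definition}

The morphism categories of $\Tw\fU$ are triangulated, with shift functor $\Pi$. The direct sum of their Grothendieck groups is a $\Z[q,q^{-1}]$-algebra $K_0(\Tw\fU)$.

\begin{lemma}\label{lem:reduced}
The 1-morphisms $\sE_i$ and $\sF_i$ are biadjoint up to grading and parity shifts, with closed units and counits. The space of 2-morphisms between two words in them is free over the bubble algebra. It has a basis indexed by the matchings with a power of $x$ on each arc and a token $1$ or $\theta$ on each arc of odd color.
\end{lemma}

\begin{proof}
The actions of $C$ on $\sE_i$ and $\sF_i$ are mates of each other. So the adjunctions of $\fW$ pass to bimodules, using the isomorphism between invariants and shifted coinvariants in \eqref{morita}.

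Around the boundary of the disc, the legs of odd color are paired off by the intervals of odd weight. Each tensor product over $C$, and each condition of $C$-linearity, takes invariants or coinvariants for one such pair. Up to $\Pi$, the 2-morphism space of $\fU$ is therefore cut out of that of $\fW$ by a primitive idempotent of the Clifford algebra generated by the tokens $c$ on these legs. Suppose there are $2s$ of them. In each layer of Theorem \ref{thm:basis}, the tokens $c$ span a module of dimension $2^s$ over this Clifford algebra. This module is simple, so the idempotent leaves a line.
\end{proof}

We need one more known result, the quantum Gabber--Kac theorem. For $\bi,\bj\in I^n$, put
\begin{equation}\label{form}
(\bi,\bj):=\sum_{\substack{w\in S_n\\ j_{w(k)}=i_k}}\ \prod_{\substack{k<l\\ w(k)>w(l)}}(-1)^{p(i_k)p(i_l)}q^{-(\alpha_{i_k},\alpha_{i_l})}.
\end{equation}
This defines a bilinear form on the free $\Q(q)$-algebra generated by the $e_i$, with words of different lengths orthogonal.

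\begin{theorem}\label{thm:GK}
The radical of \eqref{form} is the ideal generated by the left sides of \eqref{U2} and \eqref{U3}, with the idempotents omitted.
\end{theorem}

For the basic classical Lie superalgebras this is due to Yamane \cite{Ya}; no further relations occur for our simple systems. For Borcherds superalgebras in general, see \cite{BKM,Ho}.

\begin{theorem}\label{thm:main}
There is an isomorphism of $\Q(q)$-algebras
\[
\Ud\xrightarrow{\ \sim\ }\Q(q)\otimes_{\Z[q,q^{-1}]}K_0(\Tw\fU),\qquad e_i1_\lambda\mapsto[\sE_i1_\lambda],\quad f_i1_\lambda\mapsto(-1)^{p(i)p(\lambda)}[\sF_i1_\lambda].
\]
It identifies $K_0(\Tw\fU)$ modulo torsion with the $\Z[q,q^{-1}]$-subalgebra generated by the idempotents, the odd generators and the divided powers of the even generators.
\end{theorem}

We first show that the map exists and is surjective, and then that it is injective.

\begin{proof}[Proof of existence and surjectivity]
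The relations \eqref{U2} and \eqref{U3}, and their analogs for the $f_i$, follow from Lemma \ref{lem:serre}. If $i$ or $j$ is even, \eqref{U1} follows from Lemma \ref{lem:inv}.

Suppose that $i$ and $j$ are both odd. The actions of $C$ make both $E_iF_j1_\lambda$ and $F_jE_i1_\lambda$ into $C$-bimodules. For one of them $(\ell,r)=(c_E,c_F)$, and for the other $(\ell,r)=(\sqrt{-1}\,c_F,\sqrt{-1}\,c_E)$. In both cases $\ell r=c_Ec_F$, so $e=\varepsilon$. The composite in $\fU$ is this bimodule for odd $\lambda$, and it is its space of coinvariants for even $\lambda$. By \eqref{morita},
\[
\sE_i\sF_j1_\lambda\cong\Pi^{p(\lambda)}C_\lambda\otimes\varepsilon E_iF_j1_\lambda,\qquad
\sF_j\sE_i1_\lambda\cong\Pi^{p(\lambda)}C_\lambda\otimes\varepsilon F_jE_i1_\lambda.
\]
Apply the dg functor $C_\lambda\otimes-$ to Lemmas \ref{lem:inv} and \ref{lem:twisted}. As in Remark \ref{rem:classes}, we obtain
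\[
[\sE_i\sF_j1_\lambda]-[\sF_j\sE_i1_\lambda]=\delta_{ij}(-1)^{p(\lambda)}(q^{\lambda_i}-q^{-\lambda_i})[C_\lambda\otimes1_\lambda].
\]
Since $\lambda$ and $\lambda+\alpha_i$ have opposite parities, this is \eqref{U1}.

So the homomorphism exists. The Grothendieck group is spanned by the classes of the 1-morphisms of $\fU$, and these are the images of monomials in the divided powers, up to signs and powers of $q$. This proves surjectivity. It also shows that the last assertion follows from injectivity.
\end{proof}

\begin{proof}[Proof of injectivity]
For $\bi=(i_1,\dots,i_n)$, write $e_\bi:=e_{i_1}\cdots e_{i_n}$, and use similar notation for the other generators. Let $B$ be a set of words which gives a basis of the free algebra modulo \eqref{U2} and \eqref{U3}. By \eqref{U1}, the elements $e_\bi f_\bj1_\lambda$ with $\bi,\bj\in B$ span $\Ud1_\lambda$. We show that their images are linearly independent.

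For $\bv=E_\bi F_\bj1_\lambda$, consider the 2-morphisms of $\fW$ out of $\bv$ all of whose non-zero components have an arc with both ends on $\bv$. They are stable under $d$, under composition on top, and under tokens on $\bv$. Dividing by them gives a quotient dg functor $\Delta_{\bi,\bj}$ of $\Hom_\fU(\sE_\bi\sF_\bj1_\lambda,-)$. By Theorem \ref{thm:basis}, its values are finite-dimensional in each degree and bounded below. Its graded Euler characteristic therefore defines a $\Z[q,q^{-1}]$-linear map
\[
\chi_{\bi,\bj}:K_0(\Tw\fU)1_\lambda\longrightarrow\Z(\!(q)\!).
\]
This map vanishes on words shorter than $\bv$.

Now evaluate it on $\sE_{\bi'}\sF_{\bj'}1_\lambda$, where this word has the same length as $\bv$. The matchings which survive are the pairs $w$ of color-preserving bijections $\bi\to\bi'$ and $\bj\to\bj'$. Exchanging the heads of parallel arcs preserves this set of matchings. So the proof of Theorem \ref{thm:basis} shows that the decorated elements $\psi_w$ form a basis of the corresponding quotient in $\fW$.

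If such a pair $w$ exists, the same Clifford idempotents and actions are used on the source and on the target. By Morita equivalence, passing to $\fU$ then amounts to taking the 2-morphisms which supercommute with the tokens $c$, the legs of odd color being identified in order. As in Lemma \ref{lem:reduced}, this replaces the tokens $c$ in the layer of $w$ by a line. By Lemma \ref{lem:serre}(2), the line is spanned by the element obtained by using $t$ in place of $\psi$ at each crossing of two odd colors. Its parity is the number of such crossings.

The remaining decorations of an arc have Euler characteristic $(1-q^{2d_i})^{-1}$ for an even color $i$. For an odd color, they have Euler characteristic $(1-q^2)/(1-q^2)=1$. Comparing with \eqref{form}, we get
\[
\chi_{\bi,\bj}\big([\sE_{\bi'}\sF_{\bj'}1_\lambda]\big)=z_{\bi,\bj}\,(\bi,\bi')\,(\bj,\bj'),
\]
where the non-zero series $z_{\bi,\bj}$ does not depend on $\bi'$ or $\bj'$.

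Suppose that there were a non-trivial linear relation over $\Q(q)$ between the classes $[\sE_{\bi'}\sF_{\bj'}1_\lambda]$ with $\bi',\bj'\in B$. Let $n$ be the greatest total length occurring in it, and apply all $\chi_{\bi,\bj}$ of total length $n$. The shorter terms disappear. By Theorem \ref{thm:GK}, the form \eqref{form} is non-degenerate on the span of $B$, so all coefficients of length $n$ vanish. This contradicts the choice of $n$.
\end{proof}

\begin{thebibliography}{BSW23}

\bibitem[BKM98]{BKM} G.~Benkart, S.-J.~Kang and D.~Melville. Quantized enveloping algebras for Borcherds superalgebras. \emph{Trans. Amer. Math. Soc.} 350 (1998).

\bibitem[BE17]{BE} J.~Brundan and A.~P.~Ellis. Super Kac--Moody 2-categories. \emph{Proc. Lond. Math. Soc.} 115 (2017).

\bibitem[BSW21]{BSW1} J.~Brundan, A.~Savage and B.~Webster. Foundations of Frobenius Heisenberg categories. \emph{J. Algebra} 578 (2021).

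\bibitem[BSW23]{BSW2} J.~Brundan, A.~Savage and B.~Webster. The degenerate Heisenberg category and its Grothendieck ring. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 56 (2023).

\bibitem[BWW24]{BWW} J.~Brundan, W.~Wang and B.~Webster. The nil-Brauer category. \emph{Ann. Represent. Theory} 1 (2024).

\bibitem[EL16]{EL} A.~P.~Ellis and A.~D.~Lauda. An odd categorification of $U_q(\mathfrak{sl}_2)$. \emph{Quantum Topol.} 7 (2016).

\bibitem[EPV19]{EPV} A.~P.~Ellis, I.~Petkova and V.~V\'ertesi. Quantum $\gl_{1|1}$ and tangle Floer homology. \emph{Adv. Math.} 350 (2019).

\bibitem[GKV97]{GKV} V.~Ginzburg, M.~Kapranov and E.~Vasserot. Residue construction of Hecke algebras. \emph{Adv. Math.} 128 (1997).

\bibitem[HW15]{HW} D.~Hill and W.~Wang. Categorification of quantum Kac--Moody superalgebras. \emph{Trans. Amer. Math. Soc.} 367 (2015).

\bibitem[Hon99]{Ho} J.~Hong. Center and universal $R$-matrix for quantized Borcherds superalgebras. \emph{J. Math. Phys.} 40 (1999).

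\bibitem[KKT16]{KKT} S.-J.~Kang, M.~Kashiwara and S.~Tsuchioka. Quiver Hecke superalgebras. \emph{J. Reine Angew. Math.} 711 (2016).

\bibitem[Kho14]{Kh} M.~Khovanov. How to categorify one-half of quantum $\gl(1|2)$. \emph{Banach Center Publ.} 103 (2014).

\bibitem[KL10]{KL3} M.~Khovanov and A.~D.~Lauda. A categorification of quantum $\mathfrak{sl}(n)$. \emph{Quantum Topol.} 1 (2010).

\bibitem[KL11]{KL2} M.~Khovanov and A.~D.~Lauda. A diagrammatic approach to categorification of quantum groups II. \emph{Trans. Amer. Math. Soc.} 363 (2011).

\bibitem[KS17]{KS} M.~Khovanov and J.~Sussan. A categorification of the positive half of quantum $\gl(m|1)$. \emph{Trans. Amer. Math. Soc.} 369 (2017).

\bibitem[Lau10]{La} A.~D.~Lauda. A categorification of quantum $\mathfrak{sl}(2)$. \emph{Adv. Math.} 225 (2010).

\bibitem[MR20]{MR} A.~Manion and R.~Rouquier. Higher representations and cornered Heegaard Floer homology. arXiv:2009.09627.

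\bibitem[Rou08]{Ro} R.~Rouquier. 2-Kac--Moody algebras. arXiv:0812.5023.

\bibitem[Sar16]{Sar} A.~Sartori. Categorification of tensor powers of the vector representation of $U_q(\gl(1|1))$. \emph{Selecta Math.} 22 (2016).

\bibitem[Sav19]{Sav} A.~Savage. Frobenius Heisenberg categorification. \emph{Algebr. Comb.} 2 (2019).

\bibitem[Tia16]{Ti} Y.~Tian. Categorification of Clifford algebras and $U_q(\mathfrak{sl}(1|1))$. \emph{J. Symplectic Geom.} 14 (2016).

\bibitem[Web16]{We} B.~Webster. Unfurling Khovanov--Lauda--Rouquier algebras. arXiv:1603.06311.

\bibitem[Yam94]{Ya} H.~Yamane. Quantized enveloping algebras associated with simple Lie superalgebras and their universal $R$-matrices. \emph{Publ. Res. Inst. Math. Sci.} 30 (1994).

\end{thebibliography}

\end{document}
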